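# A Deterministic Distributed Algorithm for Exact Single-Source Shortest Paths in $\tilde O(\sqrt n\,D^{1/4}+D)$ Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that exact single-source shortest paths (SSSP) in a weighted directed graph can be computed deterministically in $\tilde O(\sqrt n\,D^{1/4}+D)$ rounds of the Congest model, where $n$ is the number of nodes and $D$ is the hop diameter of the network. The previous deterministic bound was the $O(n)$ of Bellman–Ford. The new bound is optimal up to polylogarithmic factors, even among randomized algorithms, when $D$ is polylogarithmic or at least $n^{2/3}$. The main tool is a deterministic replacement for Ullman–Yannakakis sampling. In $\tilde O(h+n/h+D)$ rounds we find $\tilde O(n/h)$ nodes such that every reachable pair has a nearly shortest path that visits one of them every $h$ hops.

## 1 Introduction

The sublinear-round algorithms for exact shortest paths in general networks all start from an idea of Ullman and Yannakakis [UY91]. A random set of $\tilde O(n/h)$ nodes meets a given path about every $h$ hops, so a long path can be assembled from short searches between sampled nodes.

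Agarwal, Ramachandran, King and Pontecorvi [ARKP18] replaced the sample by a deterministic *blocker set* [Kin99]. This gave the first deterministic $o(n^2)$-round algorithm for weighted all-pairs shortest paths (APSP). They left open whether the sampling can be derandomized in general, and they asked for better distributed constructions of blocker sets. Their construction starts from the $h$-hop trees of all $n$ roots. Those trees cannot be built in polynomially fewer than $n$ rounds, so the method does not help with a single source.

In this paper we compute a blocker set for all pairs without building their trees. The set blocks nearly shortest paths, has the size of the random sample up to polylogarithmic factors, and is found in $\tilde O(h+n/h+D)$ rounds (Theorem 3.1). From it we obtain a deterministic algorithm for exact directed SSSP that runs in $\tilde O(\sqrt n\,D^{1/4}+D)$ rounds (Theorem 2.7). In particular, the deterministic complexity of SSSP on networks of polylogarithmic diameter is $\tilde\Theta(\sqrt n)$.

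Section 2 gives the main algorithm. Section 3 constructs the blocker set, and Section 4 computes the distances to its nodes.

### 1.1 The Congest Model

The input is a directed graph $G=(V,E)$ whose $n$ nodes are processors with IDs $1,\dots,n$. Edge weights are nonnegative integers bounded by $\mathrm{poly}(n)$. Initially a node knows only its incident edges. In one round it may send $O(\log n)$ bits over each of them, regardless of their direction. The underlying undirected graph is connected and has diameter $D$. Local computation is unrestricted, as in [ARKP18], and we make use of this.

We write $\ell=\lceil\log_2 n\rceil$, and $\tilde O$ hides powers of $\ell$. A *word* is a string of $\mathrm{polylog}(n)$ bits. Throughout, $\varepsilon\in(0,1]$ satisfies $1/\varepsilon\le\mathrm{polylog}(n)$. Our algorithms may also be run on a reweighted subgraph of $G$, with all of $G$ available for communication.

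### 1.2 Prior Work

**Randomized Exact SSSP.** Elkin [Elk17] gave the first sublinear bound. It was improved to $\tilde O(n^{3/4}D^{1/4})$ by Ghaffari and Li [GL18] and to $\tilde O(\sqrt{nD})$ by Forster and Nanongkai [FN18]. Chechik and Mukhtar [CM20] reached $\tilde O(\sqrt n\,D^{1/4}+D)$, the bound we obtain deterministically. The best randomized bound is $\tilde O(\sqrt n+D+n^{2/5+o(1)}D^{2/5})$ [CF23, RHM+23]. The lower bound $\tilde\Omega(\sqrt n+D)$ holds for randomized algorithms, already at logarithmic diameter [DHK+12].

**Deterministic SSSP.** In undirected graphs, $(1+\varepsilon)$-approximate distances can be computed deterministically in a near-optimal number of rounds [HKN16, RGH+22]. For exact distances, or for directed reachability, we know of no earlier deterministic $o(n)$ bound on general networks of small diameter.

**APSP and Blocker Sets.** The $\tilde O(n^{3/2})$ bound of [ARKP18] was improved to $\tilde O(n^{4/3})$ in [AR20] through a faster blocker set construction, which still uses all $n$ trees. With randomization, $\tilde O(n)$ rounds suffice [BN19]. Karczmarz and Łącki [KL19] obtain a smaller blocker set from the trees of a larger one, and we use this idea too.

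**Directed Decompositions.** The directed low-diameter decomposition of [BNW22] and its distributed version [ABC+24] estimate ball sizes by sampling. Li [Li25] and Haeupler, Jiang and Saranurak [HJS25] gave deterministic sequential substitutes with overlapping parts. Our decomposition is of this overlapping type, but it needs a different construction to run in few rounds. Other borrowed tools are credited where they appear.

## 2 Overview of the SSSP Algorithm

Let $w$ be the weight function, $\delta(u,v)$ the distance, and $\delta_h(u,v)$ the least weight of a path with at most $h$ edges. We first compute approximate distances from $k\le n$ sources, assuming positive integer weights. A source may be *virtual*: it lies outside the network and has only outgoing edges, each known to its head. Approximations are never smaller than the true distance.

**Definition 2.1 (Universal Blocker Set).** A set $Q\subseteq V$ is a *universal $(h,\varepsilon)$-blocker set* if, whenever $u$ can reach $v$, there is a walk from $u$ to $v$ of weight at most $(1+\varepsilon)\delta(u,v)$ on which any $h$ consecutive vertices include a vertex of $Q$.

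**Algorithm 1: Main Algorithm**

1. Compute a nonempty universal $(h,\varepsilon)$-blocker set $Q$ of size $N=\tilde O(n/h)$, and broadcast it.
2. For each $x$ that is a source or lies in $Q$, compute at every node $v$ a value $\tilde\delta(x,v)$ with $\delta(x,v)\le\tilde\delta(x,v)\le(1+2\varepsilon)\delta_h(x,v)$.
3. The *skeleton* has an edge $(x,y)$ of weight $\tilde\delta(x,y)$ for each such $x$ and each $y\in Q\setminus\{x\}$ for which this value is finite. Let all nodes learn $(1+O(\varepsilon))$-approximations $\hat\delta(s,y)$ of the skeleton distances from each source $s$ to each $y\in Q$.
4. **Local step at $v$:** for each source $s$, output $\min\{\tilde\delta(s,v),\ \min_{y\in Q}(\hat\delta(s,y)+\tilde\delta(y,v))\}$.

**Lemma 2.2.** Algorithm 1 outputs $(1+O(\varepsilon))$-approximate distances.

*Proof.* No output is too small, by the triangle inequality. For the upper bound, take the walk of Definition 2.1 from $s$ to $v$. If $s$ is virtual, keep the first edge of a shortest path and apply the definition to the rest. Cutting the walk at the vertices of $Q$ leaves parts with at most $h$ edges, and Step 2 approximates each of them. All parts but the last form a walk in the skeleton. ∎

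We use two standard primitives. Part (b) of the first is the method of conditional expectations, used as in [CPS17].

**Lemma 2.3.** Each of the following takes $\tilde O(D+k)$ rounds.

(a) Broadcasting $k$ words located anywhere, or computing $k$ sums to which each node contributes a word.

(b) Choosing $k$ seeds of one word each, where node $v$ knows a function $\varphi_{j,v}$ of seed $j$ whose values are one-word integers, so that each $\sum_v\varphi_{j,v}$ is at most its expectation under a uniform seed.

*Proof.* For (a), pipeline over a BFS tree. For (b), fix the seeds one bit at a time. Use (a) to sum the conditional expectations for both values of the bit, and keep the smaller. ∎

We often round weights to positive integers $c(e)$, which we call *costs*, and we write $d$ for distance under costs. The *canonical tree* of a source $s$ gives each $v$ the parent $u$ of least ID with $d(s,u)+c(u,v)=d(s,v)$. Its root paths are *canonical paths*.

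A subpath of a canonical path is canonical in every subgraph that contains the subpath. Indeed, moving the source along the path or passing to such a subgraph only removes candidate parents, and it never removes the chosen one.

**Lemma 2.4 (after [LP13]).** The canonical trees of $k$ sources, truncated at distance $R$, can be computed in $\tilde O(k+R)$ rounds. The same bound holds for a *sweep*, in which each vertex of each tree receives a word from its parent and then sends a word to its children.

*Proof.* Each node keeps its best pair (distance, source) for each source and discards distances above $R$. In each step it sends its lexicographically least unsent pair to its out-neighbors.

We show by induction on $d+i$ that the $i$-th least final pair $(d,s)$ at $v$ is sent by step $d+i$. Unless the pair is present initially, the parent of $v$ has a pair $(d',s)$ with $d'<d$. That pair has rank at most $i$, because a source that precedes $s$ at the parent also precedes $s$ at $v$. So $v$ holds $(d,s)$ after step $d+i-1$. By then its first $i-1$ final pairs have been sent, and $(d,s)$ is next if it is still unsent.

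Each node thus hears the final distances of its in-neighbors and can choose its parents. In a sweep, $v$ sends its word for $s$ in step $d+i$. These steps are distinct at each node and increase along tree edges. ∎

**Theorem 2.5.** In a directed graph with positive integer weights, $(1+\varepsilon)$-approximate distances from $k$ sources can be computed deterministically in $\tilde O(\sqrt{nk}+\sqrt n\,D^{1/4}+D)$ rounds.

*Proof.* Step 1 takes $\tilde O(h+N+D)$ rounds by Theorem 3.1.

Step 2 uses the usual rounding [KS97, Nan14]. For each power of two $W\le\mathrm{poly}(n)$, put $\omega=\varepsilon W/h$ and apply Lemma 2.4 with $c=\lceil w/\omega\rceil$ and $R=h/\varepsilon+h$. A path $P$ with at most $h$ edges and weight in $(W/2,W]$ has $c(P)\le R$ and $\omega c(P)\le(1+2\varepsilon)w(P)$. We take the least value of $\omega d(x,v)$ over all $W$ and round it down to an integer. This takes $\tilde O(h+N+k)$ rounds.

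Step 3 takes $\tilde O(D+N(k+\sqrt D))$ rounds, by Theorem 4.1 with $\tau=\min\{N,\lceil\sqrt D\rceil\}$. Now choose $h=\min\{n,\lceil(n(k+\sqrt D))^{1/2}\rceil\}$ and divide $\varepsilon$ by a constant. ∎

The next reduction is due to Rozhoň, Haeupler, Martinsson, Grunau and Zuzic [RHM+23], building on [KS97]. We prove it in the form we need.

**Lemma 2.6.** Exact SSSP reduces deterministically to $O(\log^2 n)$ applications of Theorem 2.5 with $k=1$ and $\varepsilon=\Theta(1/\log n)$.

*Proof.* One application with unit weights finds the nodes reachable from the source $s$. We ignore the others.

*Smoothing.* Suppose the weights are positive integers. Call $p:V\to\mathbb R$ *$(\alpha,\theta)$-smooth* if $p(s)=0$, $p\ge\delta(s,\cdot)$, and $p(v)-p(u)\le\alpha\delta(u,v)+\theta$ for all $u,v$. Let $\theta_0\ge2$ be a polynomially bounded power of two exceeding all finite distances, and let $\eta=1/\log_2\theta_0$. The function equal to $0$ at $s$ and $\theta_0$ elsewhere is $(1,\theta_0)$-smooth. We show how to pass from $(\alpha,\theta)$ to $(\alpha',\theta/2)$, where $\alpha'=\alpha+\eta\le2$. Repeating this gives a $(2,1)$-smooth function.

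Let $q(v)=\min_u(p(u)+\alpha'\delta(u,v))$. This function is $(\alpha',0)$-smooth and satisfies $p-\theta\le q\le p$. It suffices to approximate it from above within $\theta/2$, keeping the value $0$ at $s$.

If $u$ attains the minimum for $v$, then smoothness of $p$ gives $\delta(u,v)\le\theta/\eta$. Each $x$ on a shortest $u$–$v$ path has $q(x)=p(u)+\alpha'\delta(u,x)$. Hence $p(x)\in[p(u),p(u)+Y]$, where $Y=3\theta/\eta$.

Partition the line into intervals of length $4Y$ in two ways, starting at $0$ and at $2Y$. In one of them, all these values $p(x)$ lie in one interval. For each partition, keep the edges whose endpoints have $p$-values in the same interval, and multiply their weights by $\alpha'$. Join a virtual source to every $u$ with weight $p(u)-\mathrm{base}(u)+\eta$, where $\mathrm{base}(u)$ is the left end of its interval.

Apply Theorem 2.5 with $\varepsilon=\eta/26$, working in integer multiples of $\eta$, and add $\mathrm{base}(v)-\eta$ to the estimate at $v$. Distances in this instance are at most $13\theta/\eta$, so the error is at most $\theta/2$. Both results are at least $q(v)$, and the smaller is at most $q(v)+\theta/2$.

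*Scaling.* Put $w_0=Bw$, where $B$ is a large constant times $n^2$. Given nonnegative integer weights $w_i$, compute a $(2,1)$-smooth $p$ for $w_i+1$. Set $\pi_i=\lfloor p/2\rfloor$ and
$$w_{i+1}(u,v)=w_i(u,v)+2+\pi_i(u)-\pi_i(v)\ \ge 0.$$
The corresponding distances satisfy $\delta_{i+1}(s,v)\le\delta_i(s,v)/2+2n+1$. So $\delta_I(s,v)=O(n)$ for some $I=O(\log n)$, and all weights stay polynomially bounded.

The quantity $\delta_I(s,v)+\sum_{i<I}\pi_i(v)$ is the distance under $Bw+2I$. Therefore $\sum_{i<I}\pi_i(v)$ is within $O(n\log n)<B/2$ of $B\delta(s,v)$, which determines $\delta(s,v)$. ∎

Running the algorithm on the positive weights $nw+1$ also lets each node choose a parent along a tight edge. We arrive at the main result.

**Theorem 2.7.** In a directed or undirected graph with nonnegative integer weights bounded by $\mathrm{poly}(n)$, exact distances from a source and a shortest path tree can be computed deterministically in $\tilde O(\sqrt n\,D^{1/4}+D)$ rounds of the Congest model.

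## 3 Computing a Universal Blocker Set Deterministically

**Theorem 3.1.** For positive integer weights and $1\le h\le n$, a universal $(h,\varepsilon)$-blocker set of size $\tilde O(n/h)$ can be computed deterministically in $\tilde O(h+n/h+D)$ rounds.

Consider first an acyclic graph with a known topological order, and suppose each half of the order already has a blocker set. A path changes halves at most once, so a long shortest path meets one of the two sets early. It is then enough to block the trees rooted at those sets.

A general graph has no such order, and even in an acyclic graph we do not know one. We use the following substitute.

Let $H$ be a directed graph with positive integer costs, on $N\le n$ nodes of the network. Let $M$ be the least power of two that is at least $1002\ell^2$. Fix a leaf size $\tau\ge1$ and a *padding* $\rho(U)>0$ for each vertex set $U$, depending only on $|U|$. Put
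$$K(U)=100\ell(2M+1)\rho(U).$$

**Definition 3.2 (Decomposition).** A *decomposition* of $H$ is a rooted tree of vertex sets, called *bags*. The root contains all vertices, each child is a subset of its parent, and a bag is a leaf exactly when it has at most $\tau$ vertices. The depth is at most $M$, and each vertex lies in at most $M$ bags of each depth.

Each internal bag $U$ has a set $F_U$ of *known edges* of $H[U]$ and a set $Z_U\subseteq U$ of *exceptional vertices*. It is of one of two kinds.

- A *core bag* has a *center* $x\in U$, a *core* $C\subseteq U$, and the single child $U\setminus C$. Every vertex of $C$ has paths to and from $x$ in $F_U$, each of cost at most $K(U)$.
- A *split bag* has two children. Every path $P$ in $H[U\setminus Z_U]$ can be cut, by deleting edges, into subpaths that are each assigned to a child containing them. Each child receives at most $\max\{1,\lceil c(P)/\rho(U)\rceil\}$ subpaths.

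The internal bags in the subtree of $U$ have total size at most $M^2|U|$, so there are $\tilde O(|U|/\tau)$ of them. Unknown edges and exceptional vertices will occur only in Section 4.

### 3.1 The Blocker Set Algorithm

The algorithm uses two lemmas that are proved in the following subsections.

**Lemma 3.3.** If $H$ is a subgraph of $G$ on $V$ and $\rho\ge1$ is the same for all bags, a decomposition with $F_U=E(H[U])$ and $Z_U=\emptyset$ can be computed in $\tilde O(\rho+n/\tau+D)$ rounds.

**Lemma 3.4.** Suppose we are given $k$ sets $U\subseteq V$, with each vertex in at most $M$ of them, and integers $\beta(U)\ge1$. Each $U$ contains at most $\sigma$ sources, whose canonical trees in $H[U]$ are truncated at distance $R$. In $\tilde O(\sigma+R+k+D)$ rounds we can find, for every $U$, a subset of size $\tilde O(|U|/\beta(U))$ that meets each root path with at least $\beta(U)$ vertices in these trees.

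Algorithm 2 handles one cost function. It has parameters $h\le n$ and $1\le\kappa\le\mathrm{polylog}(n)$. If $h$ is below a suitable polylogarithmic threshold, it returns $V$. Otherwise $\rho$ is the largest integer for which $K\le h/16$, and $\tau=\tilde\Theta(n/h)$ is fixed in the proof of Lemma 3.5.

**Algorithm 2: Blocker Set for One Scale**

1. Compute a decomposition using Lemma 3.3. Let $X$ be its set of centers.
2. Process the depths from the bottom up, and the bags $U$ of each depth in parallel.
   - If $U$ is a leaf, set $Q_U=U$.
   - If $U$ is a core bag with child $U'$, set $Q_U=Q_{U'}$.
   - If $U$ has children $U_1,U_2$, obtain $Q_U$ from Lemma 3.4 with sources $Q_{U_1}\cup Q_{U_2}$, radius $\rho$, and $\beta(U)=\lceil|U|/\tau\rceil$.
3. Apply Lemma 3.4 to $V$ with sources $Q_V\cup X$, radius $(\kappa+1)h$, and $\beta=\lceil h/8\rceil$. Return the resulting set $Q$.

**Lemma 3.5.** Algorithm 2 takes $\tilde O(h+n/h+D)$ rounds and returns $\tilde O(n/h)$ vertices. For every walk $P$ with $c(P)\le\kappa h$, there is a walk with the same endpoints and cost at most $c(P)+h$ that meets $Q$ or has at most $h/2$ edges.

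*Proof.* Every $Q_U$ has size $\tilde O(\tau)$, and there are $\tilde O(n/\tau)=\tilde O(h)$ internal bags and centers. Lemmas 3.3 and 3.4 give the bounds on rounds and size.

Define $g(U)=1$ at a leaf, $g(U)=g(U')$ at a core bag, and $g(U)=g(U_1)+g(U_2)+\beta(U)$ at a split bag. We claim:

> A canonical path of $H[U]$ that has cost at most $\rho$, has at least $g(U)$ vertices, and avoids all cores, meets $Q_U$.

This is clear at a leaf. At a core bag the path lies in the child, and induction applies. At a split bag, each child receives at most one subpath. So for some $i$, the first $g(U_1)+g(U_2)$ vertices include $g(U_i)$ consecutive vertices of $U_i$. These form a canonical path of $H[U_i]$, so by induction they include some $s\in Q_{U_i}$. From $s$ onward, the path is a root path in the tree of $s$ with at least $\beta(U)$ vertices. It therefore meets $Q_U$, proving the claim.

Summing over the bags gives $g(V)=\tilde O(1+n/\tau)$, with a hidden factor independent of $\tau$. Since $\kappa h/\rho$ is polylogarithmic, we can fix $\tau=\tilde\Theta(n/h)$ so that
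$$(\kappa h/\rho+1)\,g(V)\le h/8.$$

Cut $P$ greedily into maximal pieces of cost at most $\rho$, separated by single edges. There are at most $\kappa h/\rho+1$ pieces. Replace each by the canonical path with the same endpoints. If the new walk avoids $Q_V$ and all cores, the claim shows that it has at most $h/8$ vertices, and we are done.

Otherwise, follow it to its first vertex $y$ in $Q_V$ or in a core. This takes at most $h/8+\rho$ edges. Let $x=y$ if $y\in Q_V$, and otherwise let $x$ be the center of that core. Go from $y$ to $x$ at cost at most $K$, and then take the canonical path from $x$ to the end of $P$. As $d(x,y)\le K$, the total cost is at most $c(P)+2K\le c(P)+h$.

The last part is a root path in a tree of Step 3. If it has at least $\lceil h/8\rceil$ vertices, it meets $Q$. If not, the whole walk has at most $h/8+\rho+K+h/8\le h/2$ edges. ∎

*Proof of Theorem 3.1.* Put $\varepsilon_0=\varepsilon/(4\ell)$, $\kappa=2/\varepsilon_0+1$, and $h_0=\lfloor h/(4\kappa+10)\rfloor$. If $h_0=0$, return $V$. Otherwise run Algorithm 2 with parameter $h_0$ and costs $\lceil w/\omega\rceil$, for every power of two $\omega$ between $\varepsilon_0/2$ and the largest weight. Let $Q$ be the union of the outputs.

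For a walk $P$ with exactly $h_0$ edges, choose $\omega$ with $\varepsilon_0w(P)/2<\omega h_0\le\varepsilon_0w(P)$. Then $c(P)\le\kappa h_0$. Lemma 3.5 gives a replacement of weight at most $w(P)+2\omega h_0\le(1+2\varepsilon_0)w(P)$. The replacement has at most $(\kappa+1)h_0$ edges, and at most $h_0/2$ if it avoids $Q$.

Now start with a shortest path and repeat the following $\ell$ times. Cut the current walk at the vertices of $Q$ into *stretches*. Divide each stretch into segments of $h_0$ edges and a shorter remainder, and replace each segment.

A new stretch arises within one old stretch. It consists of halved segments, at most one remainder, and parts of at most two replacements that meet $Q$. So the largest number $\lambda$ of edges in a stretch becomes at most $\lambda/2+(2\kappa+3)h_0$.

At the end every stretch has at most $2+(4\kappa+6)h_0<h$ vertices. The weight has grown by a factor of at most $(1+2\varepsilon_0)^\ell\le1+\varepsilon$. ∎

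### 3.2 An Algorithm for Blocking Given Trees

*Proof of Lemma 3.4.* Compute the trees using Lemma 2.4. The overlap costs a factor $M$. We describe the algorithm for one set $U$; all sets are handled in parallel. We may assume $\beta=\beta(U)\le n$, since otherwise the empty set will do.

Start with $S=U$ and halve it repeatedly. Let $\gamma$ be a large constant times $\ell^3$. Along each root path, divide the vertices of $S$ into consecutive groups of $\gamma$, starting at the root. One sweep lets the last vertex of each complete group learn the group. There are at most $n^2$ groups.

Keep each vertex of $S$ with probability $1/2$, using $\gamma$-wise independent bits generated from a one-word seed. Call a group *bad* if fewer than $\theta\gamma$ of its vertices are kept, where $\theta=\frac12(1-\frac1{2\ell})$. By Hoeffding's inequality, this has probability at most $n^{-5}$. The number of kept vertices plus $n$ times the number of bad groups thus has expectation at most $|S|/2+1/4$. Lemma 2.3(b) finds a seed with no bad group and at most $|S|/2$ kept vertices.

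A root path with $b$ vertices of $S$ retains at least $\theta(b-\gamma)$ of them. After $j\le\ell$ halvings, a root path with $\beta$ vertices therefore retains at least $\theta^j\beta-\gamma\ge\beta/2^{j+1}-\gamma$. Use the largest $j\geq1$ for which the last expression is positive, or $j=0$ if there is none. Then $|S|\le|U|/2^j\le4\gamma|U|/\beta$. ∎

### 3.3 Algorithms for Computing the Decomposition

Fix a bag $U$ and write $K=K(U)$. A *potential* for an edge set $F$ is a function $f:U\to[0,K]$ with $f(v)-f(u)\le c(u,v)$ for all $(u,v)\in F$. The maximum of two potentials is a potential.

Put $\eta=1/(10^4\ell)$. An *oracle call* takes a vector $b\in\mathbb R^U$ with $\|b\|_1\le5$. It may enlarge $F_U$ and $Z_U$, and it then returns $f$ such that:

- **(O1)** $f$ is a potential for $F_U$ and for the edges of $H[U\setminus Z_U]$;
- **(O2)** $\langle b,f\rangle\ge\langle b,g\rangle-\eta K$ for every potential $g$ for $F_U$.

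The oracle also serves the reversed graph: call it with $-b$ and take $K-f$.

The next lemma takes the place of sampling. It either separates $U$ or finds a vertex close to most of $U$ in both directions. The search halves a set of candidates repeatedly, and after each halving it discards the candidates that the oracle shows to be poorly connected.

**Lemma 3.6.** Let $\Delta=K/(100\ell)$ and $q=1/(1000\ell)$. With $O(\ell)$ oracle calls and polylogarithmically many sums over $U$, we can find one of the following.

(i) A *gap*: a function $f$ satisfying (O1) and a number $a$, such that at least $q|U|$ vertices have $f\le a$ and at least $q|U|$ have $f\ge a+\Delta$.

(ii) A vertex $x$ such that at least half of $U$ has paths to and from $x$ in $F_U$ of cost at most $K$.

*Proof.* Let $B^-_r(X)$ be the set of vertices with a path to $X$ in $F_U$ of cost at most $r$. Define $B^+_r(X)$ likewise for paths from $X$. Write $\mathrm E_A f$ for the average of $f$ over $A$, and put $r_i=4\Delta i$. Note that $\eta K=\Delta/100$.

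Until a gap is found, we construct nonempty sets $S_0\supseteq S_1\supseteq\cdots$ such that, for either sign,
$$X\subseteq S_i\ \text{ and }\ |B^\pm_{r_i}(X)|\le q|U|\quad\Longrightarrow\quad|X|\le|S_i|/20.\tag{1}$$
This holds for $S_0=U$, and it remains true when $F_U$ grows.

Suppose $|S_i|>1$. Find by binary search the set $A$ of its $\lceil|S_i|/2\rceil$ vertices of least ID. Call the oracle with the objective $\langle b,g\rangle=\mathrm E_Ag-4\mathrm E_Ug$, obtaining $f$.

Let $m$ be a median of $f$ on $U$. Replacing $f$ by $\max\{f-m,0\}$ lowers $\mathrm E_Af$ by at most $m$ and lowers $\mathrm E_Uf$ by at least $m/2$. It thus raises the objective by at least $m$, and (O2) gives $m\le\Delta/100$. If more than $q|U|$ vertices have $f>2\Delta$, we have a gap with $a=\Delta$.

Otherwise let $X^-=\{v\in A:f(v)>r_i+2\Delta\}$. Every vertex of $B^-_{r_i}(X^-)$ has $f>2\Delta$. Hence (1) gives $|X^-|\le|S_i|/20\le|A|/10$.

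Now let $X\subseteq A\setminus X^-$ satisfy $|B^-_{r_{i+1}}(X)|\le q|U|$. The function $g(v)=\max\{r_{i+1}-d_{F_U}(v,X),0\}$ is a potential for $F_U$. There are at most $\ell$ halvings, so $r_{i+1}\le4\Delta\ell$. Replacing $f$ by $\max\{f,g\}$ raises each value on $X$ by at least $2\Delta$, and it raises $\mathrm E_Uf$ by at most $4\Delta\ell q$. By (O2),
$$2\Delta\,|X|/|A|-16\Delta\ell q\le\Delta/100,$$
so $|X|\le0.013|A|$.

Repeat this in the reversed graph, obtaining a gap or a set $X^+$. Put $S_{i+1}=A\setminus(X^-\cup X^+)$. Then $|S_{i+1}|\ge0.8|A|$, so (1) holds for $i+1$.

We end with a single vertex $x$. By (1), both $B^+_r(x)$ and $B^-_r(x)$ have more than $q|U|$ vertices, where $r=4\Delta\ell$. Call the oracle with the objective $\mathrm E_Ug-g(x)$. The returned $f$ is at most $f(x)+r$ on $B_r^+(x)$. If at least $q|U|$ vertices have $f\ge f(x)+r+\Delta$, we have a gap.

Otherwise the objective value of $f$ is at most $r+\Delta+qK$. Applying (O2) to $g=\min\{K,d_{F_U}(x,\cdot)\}$ gives
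$$\mathrm E_Ug\le r+\Delta+qK+\eta K<K/10.$$
So fewer than a tenth of the vertices are farther than $K$ from $x$. The same step in the reversed graph gives a gap or completes (ii). ∎

**Lemma 3.7.** A decomposition can be built one depth at a time, using $O(\ell)$ oracle calls per internal bag. It also uses searches in $F_U$ to distance $K(U)$, to and from each center. All other work takes $\tilde O(D+N/\tau)$ rounds.

*Proof.* Apply Lemma 3.6 to all internal bags of the current depth in parallel. In case (ii), make $U$ a core bag whose core consists of the vertices within distance $K$ of $x$ in both directions.

In case (i), note that $\Delta=(2M+1)\rho$, where $\rho=\rho(U)$. For an index $j\in\{0,\dots,2M-1\}$ chosen below, put $\theta=a+j\rho$ and create the children
$$U_1=\{v\in U:f(v)\le\theta+\rho\},\qquad U_2=\{v\in U:f(v)>\theta\}.$$
In both cases every child has at most $(1-q)|U|$ vertices, so the depth is at most $1000\ell^2$.

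To cut a path $P$ of $H[U\setminus Z_U]$, take a maximal, possibly empty, prefix in $U_2$, then a maximal run in $U_1$, and continue alternately. A run in $U_1$ starts at a value at most $\theta$, and the vertex following the run has value above $\theta+\rho$. By (O1), each return to $U_2$ uses more than $\rho$ of the cost of $P$. This gives the bound required of a split bag.

To control the overlap, let $m_v$ be the number of bags of depth $i$ containing $v$. We maintain $\sum_v2^{m_v}\le2^{i+1}n$, which implies $m_v\le M$. Choose the indices $j$ of the different bags uniformly and $M$-wise independently, from a one-word seed. A vertex lies in both children of a bag for at most one value of $j$. The expected new value of $2^{m_v}$ is therefore at most
$$2^{m_v}\left(1+\tfrac1{2M}\right)^M\le2\cdot2^{m_v}.$$
Lemma 2.3(b) finds a seed that maintains the invariant.

Each depth has at most $MN/\tau$ internal bags. By Lemma 2.3, all the sums take $\tilde O(D+N/\tau)$ rounds, and all nodes learn the shape of the tree and the sizes of the bags. ∎

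It remains to implement the oracle when the edges of $H$ are links of the network. We use a regularizer of the type introduced by Sherman [She17]; see also [JST19]. The variant below has no global normalization, so its iterations involve only neighbors.

**Lemma 3.8.** Let $H$ be a subgraph of $G$ and $1\le K\le\mathrm{poly}(n)$. An oracle call with $F_U=E(H[U])$ and $Z_U=\emptyset$ takes $\tilde O(K)$ rounds and uses only the edges of $H[U]$.

*Proof.* For an edge $e=(u,v)$, write $(Bx)_e=x_v-x_u$ and $a_e=\min\{1,c(e)/K\}$. The potentials are the vectors $Kx$ with $x\in[0,1]^U$ and $Bx\le a$. For $x\in[0,1]^U$ and $y\ge0$ indexed by the edges, define
$$r(x,y)=\frac{\|x\|_2^2}{n}+\sum_{e=(u,v)}y_e\big(x_u^2+x_v^2+30(\ln y_e-1)\big),$$
$$\Phi(s,z)=\max_{x,y}\ \langle s,x\rangle+\langle z,y\rangle-r(x,y).$$
The function $r$ is convex, since $yx^2+15y\ln y$ has a positive definite Hessian for $|x|\le1$ and $y>0$.

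Start with $s^0=0$ and $z^0_e=-\lceil30\ln(30n^2)\rceil$, so that $\Phi(s^0,z^0)\le1$. In step $t=1,\dots,T$ we find a pair $(x^t,y^t)$ that attains $\Phi(s^t,z^t)$, where
$$s^t=s^{t-1}+b-B^{\mathsf T}y^t,\qquad z^t=z^{t-1}+Bx^t-a.$$

*Finding the pair.* By convexity of $r$, it suffices to solve
$$y_e=\exp\frac{z^{t-1}_e+x_v-x_u-a_e-x_u^2-x_v^2}{30},\qquad x_v=\operatorname{clip}\frac{s^{t-1}_v+b_v-(B^{\mathsf T}y)_v}{2/n+2\sum_{e\ni v}y_e},$$
where clip truncates to $[0,1]$. Changing $x$ by $\nu$ in the maximum norm changes each $\ln y_e$ by at most $\nu/5$. If each $\ln y_e$ changes at rate at most $1$, the second quotient changes at rate at most $3/2$ while it lies in $[0,1]$. Alternating the two equations is thus a contraction with factor $0.3$, and it converges to a solution. In each iteration, neighbors exchange their values $x_v$.

*Accuracy.* We allow each pair to miss the maximum by $1/T$. Then
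$$\Phi(s^t,z^t)-\Phi(s^{t-1},z^{t-1})\le\langle b,x^t\rangle-\langle a,y^t\rangle+1/T,$$
because the terms containing $B$ cancel. If $x^*\in[0,1]^U$ and $Bx^*\le a$, then $\langle s^t,x^*\rangle\ge\sum_{i\le t}(\langle b,x^*\rangle-\langle a,y^i\rangle)$. Using $(x^*,y^*)$ as a candidate in $\Phi(s^t,z^t)$, we obtain for all $t\le T$ and $y^*\ge0$
$$\sum_{i\le t}\langle b,x^*-x^i\rangle+\langle z^t,y^*\rangle\le r(x^*,y^*)+2.\tag{2}$$

Let $\bar x$ be the average of $x^1,\dots,x^T$. Taking $y^*=0$ in (2) gives $\langle b,\bar x\rangle\ge\langle b,x^*\rangle-3/T$. Taking $x^*=0$, and $y^*$ equal to $T$ on $e$ and $0$ elsewhere, gives $z^t_e\le30\ln T$. Consequently
$$(B\bar x-a)_e=(z^T_e-z^0_e)/T=O(\log(nT)/T).$$

Put $\xi=\eta/8$, and choose $T=\tilde O(K)$ so that $T\ge1/\xi$ and this bound is at most $\xi/K$. Since $c(e)\ge1$, the function $f=K\bar x/(1+\xi)$ is a potential. Its objective value is within $(3/T+5\xi)K\le\eta K$ of the optimum.

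*Precision.* Inductively, (2) at time $t-1$ gives $y_e\le2T$ throughout step $t$. All quantities are then polynomially bounded, and the denominators are at least $2/n$. Perturbing the exact pair by $\nu$, and $(s^t,z^t)$ accordingly, changes both $\Phi$ and the value of the pair by at most $\mathrm{poly}(n)\,\nu\log(1/\nu)$. So $O(\log n)$ iterations with $O(\log n)$-bit numbers give the allowed error $1/T$. ∎

*Proof of Lemma 3.3.* Use Lemma 3.7, with Lemma 3.8 for the oracle calls and Lemma 2.4 for the searches. Here $K=\tilde O(\rho)$, and each edge serves at most $M$ bags of each depth. ∎

## 4 Computing Distances in the Skeleton Deterministically

Skeleton edges need not be links of the network, so the skeleton is processed by broadcasts. Dijkstra's algorithm would use $N$ successive broadcasts and lead to $\tilde O(\sqrt{nD})$ rounds overall. We reduce their number by a factor $\tau$. This is the tradeoff that [FN18] obtains with randomization.

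**Theorem 4.1.** Let $H$ be a directed graph on a known set of $N$ nodes, with positive integer weights bounded by $\mathrm{poly}(n)$, in which each edge is known to its head. Consider $k$ sources, each a vertex of $H$ or virtual. For $1\le\tau\le N$, all nodes can deterministically learn $(1+O(\varepsilon))$-approximate distances from the sources to all vertices of $H$ in $\tilde O(DN/\tau+N(\tau+k))$ rounds.

### 4.1 The Skeleton Algorithm

The following lemma is proved in Section 4.2.

**Lemma 4.2.** For any positive integer costs and any padding, both bounded by $\mathrm{poly}(n)$, all nodes can learn a decomposition of $H$ in $\tilde O(DN/\tau+N\tau)$ rounds. They also learn all sets $F_U$ and $Z_U$, and $\sum_U|Z_U|=\tilde O(\tau)$.

We use it to publish most of the edges of some nearly shortest path. The resulting subgraph resembles the missing spanners of [KP22]. Letting the radius of a core be proportional to the size of its bag follows the approximate topological orders of [BGW20].

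**Lemma 4.3.** In $\tilde O(DN/\tau+N\tau)$ rounds, all nodes can learn a set $E'$ of edges of $H$ and a set $Z$ of $\tilde O(\tau)$ vertices with the following property. For every simple path $P$ avoiding $Z$, there is a walk with the same endpoints, of weight at most $(1+4\varepsilon)w(P)$, that has $\tilde O(N/\tau)$ edges outside $E'$.

*Proof.* For each power of two $W\le\mathrm{poly}(n)$, put $\omega=\varepsilon W/N$ and apply Lemma 4.2 with $c=\lceil w/\omega\rceil$. Choose the padding so that $K(U)=|U|/M^2$. Then $|U|/\rho(U)$ is polylogarithmic, and the values $K(U)$ of the internal bags sum to at most $N$.

Broadcast all edges inside leaves, of which there are $\tilde O(N\tau)$. Let $E'$ consist of these edges and all sets $F_U$, and let $Z$ be the union of all sets $Z_U$, over all $W$.

Given a path $P$ with at least one edge, use the decomposition with $W/2<w(P)\le W$. Then $c(P)\le N/\varepsilon+N$. We transform $P$ from the root down, one depth at a time. The current walk has three kinds of parts:

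- *pieces*, which are disjoint subpaths of $P$, each assigned to a bag containing it;
- *links*, which are single edges of $P$;
- *detours*, which use only edges of $E'$.

Initially $P$ is one piece, assigned to the root. When an internal bag $U$ is processed, let it have $p(U)$ pieces of total cost $L(U)$, and put $e(U)=1+L(U)/\rho(U)$.

At a split bag, cut its pieces as in Definition 3.2. The deleted edges become links.

At a core bag whose pieces meet the core, let $y$ and $y'$ be the first and last core vertices on these pieces. Replace everything from $y$ to $y'$ by a detour through the center. The edge into $y$ and the edge out of $y'$ become links if they belonged to pieces. At any core bag, the remaining pieces of $U$ avoid the core and pass to the child.

In both cases each child receives at most $p(U)+e(U)$ pieces, and at most $2(p(U)+e(U))$ links are created. Pieces of other bags can only disappear. Hence $p(U)$ is at most $1$ plus the sum of $e$ over the proper ancestors of $U$. The subtree of $U$ has $\tilde O(|U|/\tau)$ internal bags, so the number of links is
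$$\tilde O\Big(\sum_U e(U)\frac{|U|}{\tau}\Big)=\tilde O\Big(\frac1\tau\sum_U\big(|U|+L(U)\big)\Big)=\tilde O(N/\tau).$$
Here we used that the values $L(U)$ at any one depth sum to at most $c(P)$.

At the end all pieces lie in leaves, so only links can lie outside $E'$. The detours have total weight at most $2\omega N=2\varepsilon W\le4\varepsilon w(P)$. ∎

*Proof of Theorem 4.1.* Cut a shortest path from a source at the vertices of $Z$. Apply Lemma 4.3 to each part, after setting aside its first and last edges. Each part is then approximated by a walk with at most $\beta=\tilde O(N/\tau)$ edges outside $E'$, starting at a source or in $Z$. It suffices for all nodes to learn approximate weights of the lightest such walks, since they can combine these locally.

Fix a starting vertex $x$ and a power of two $W$. Put $\omega=\varepsilon W/\beta$, and raise the weight of each edge outside $E'$ to $\omega$ if it is smaller. A walk of the above kind with weight in $(W/2,W]$ grows by a factor of at most $1+2\varepsilon$, to at most $2W$. We compute the modified distances from $x$ up to $2W$, in $O(\beta/\varepsilon)$ steps.

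Suppose all nodes know the vertices at distance less than $i\omega$ and their distances. For $i=1$ this follows from $E'$ alone. Every other vertex computes its best value over incoming edges from these vertices, and broadcasts it if it is less than $(i+1)\omega$. All nodes then extend the known values along $E'$.

This determines all distances below $(i+1)\omega$. Indeed, on a shortest path of such weight, the last edge outside $E'$ starts at distance less than $i\omega$. Each vertex broadcasts at most once for each $x$ and $W$. Running all $\tilde O(\tau+k)$ searches in lockstep takes $\tilde O(D\beta+N(\tau+k))$ rounds. ∎

### 4.2 An Algorithm for Computing Potentials with Few Broadcasts

The oracle of Lemma 3.8 would broadcast too many words here. We use cutting planes instead, as [BBE+22] do for the communication complexity of matching. All nodes compute a potential for the known edges, and then they learn some edges that it violates. The difficulty is to make a batch of violated edges count for many units of progress, although their constraints may be strongly correlated.

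We first show how to collect a batch. This combines representative sets [Lov77] with the pipelining of [GKP98]. A *vertex cover* of an edge set contains an endpoint of each of its edges.

**Lemma 4.4.** For each $U$ in a known list of bags, let $t_U\ge0$ be a known integer and let $E_U$ be a set of edges known to their heads. In $\tilde O(D+\sum_U(t_U+1)^2)$ rounds, all nodes can learn sets $J_U\subseteq E_U$ such that each vertex cover of $J_U$ of size at most $t_U$ also covers $E_U$.

*Proof.* Identify vertices with their IDs. Assign to the edge $(u,v)$ the rational vector $(u^iv^j)_{0\le i,j\le t_U}$, and let $J_U$ be a basis among the edges of $E_U$. Suppose $Z$ covers $J_U$ and $|Z|\le t_U$. Put $\phi(x)=\prod_{z\in Z}(x-z)$. Then $\phi(u)\phi(v)$ is a linear function of the vector of $(u,v)$. It vanishes on $J_U$, hence on $E_U$, so $Z$ covers $E_U$.

Place different bags in independent subspaces. In each step, every node sends to its parent in a BFS tree one edge independent of those it has sent, if it holds one. By induction, a node of height $j$ has sent at least $\min\{i,\text{rank of its subtree}\}$ edges by step $j+i$. For before that step, either some child has delivered $i$ independent edges or every child has delivered a basis of its subtree. The root thus obtains a basis within the stated time and broadcasts it. ∎

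Fix a call to the oracle for a bag $U$. If $K\le1$, every function into $[0,K]$ is a potential and the call is trivial. So assume $K>1$.

In the spirit of Vaidya's method [Vai96], we choose the potential by minimizing a convex function that grows when edges are added. Our function has separate terms for each vertex, which lets us count progress vertex by vertex.

Put $\xi=\eta/10$ and $p=40\ell$. A *scale* is a power of two in $[\xi,40pK]$. Let $f$ be a potential for $F$. The *slack* of $e=(u,v)$ is $s_e(f)=c(e)+f(u)-f(v)$, which is nonnegative on $F$.

Consider a path $\pi$ in $F$ that may traverse edges in either direction. Let $S^+$ and $S^-$ be the total slack of its forward and backward edges. Its *strength* at scale $\sigma$ is
$$\big((1+S^+/\sigma)(1+S^-/\sigma)\big)^{-p}.$$
Removing a cycle from a walk cannot decrease its strength. Let $z_{v,\sigma}(x;f)$ be the largest strength of a path from $v$ to $x$, or $0$ if there is none. Define
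$$T^F_{v,\sigma}(f)=\sum_{x\in U}z_{v,\sigma}(x;f),\qquad\Psi_F(f)=\sum_{v\in U}\sum_\sigma\ln T^F_{v,\sigma}(f).$$
Since $1\le T^F_{v,\sigma}\le n$, we have $0\le\Psi_F\le\Psi_{\max}$ for a number $\Psi_{\max}=\tilde O(|U|)$. Finally put
$$\Gamma_F(f)=\Psi_F(f)-\frac{\Psi_{\max}}{\xi K}\langle b,f\rangle.$$
This is a continuous function on the nonempty compact convex set of potentials for $F$.

**Algorithm 3: Oracle for a Bag $U$, with an Integer Parameter $t$**

1. **Local step at each node:** compute the lexicographically least potential $f$ for $F_U$ that minimizes $\Gamma_{F_U}$.
2. Call an edge $e$ of $H[U]$ *violated* if $s_e(f)<-\xi$. Apply Lemma 4.4 with $t_U=t$ to the violated edges, obtaining $J$.
3. If $J$ has a vertex cover of size at most $t$, add the lexicographically first one to $Z_U$ and return $f/(1+\xi)$. Otherwise add $J$ to $F_U$ and go to Step 1.

The vector $b$ and the set $F_U$ are known to all nodes, so $f$ is never transmitted. The output satisfies (O1), because the cover meets every violated edge and costs are at least $1$. The objective value of $f$ is within $\xi K$ of the optimum for $F_U$, and dividing by $1+\xi$ loses at most $5\xi K$ more. So (O2) holds as well.

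**Lemma 4.5.** Algorithm 3 stops after $\tilde O(1+|U|/(t+1))$ iterations.

*Proof.* All values of $\Gamma$ lie in an interval of length $\Psi_{\max}(1+10/\xi)=\tilde O(|U|)$. It suffices to show that adding $J$ raises the minimum by $\Omega((t+1)/p)$.

Let $f$ and $f'$ be the minimizers for $F$ and $F'=F\cup J$, and let $m=(f+f')/2$. All three are potentials for $F$. Define
$$A_{v,\sigma}=\ln\frac{T^F_{v,\sigma}(f)\,T^F_{v,\sigma}(f')}{T^F_{v,\sigma}(m)^2},\qquad B_{v,\sigma}=\ln\frac{T^{F'}_{v,\sigma}(f')}{T^F_{v,\sigma}(f')}.$$
Since $\Gamma_F(m)\ge\Gamma_F(f)$,
$$\Gamma_{F'}(f')-\Gamma_F(f)\ge\sum_{v,\sigma}(A_{v,\sigma}+B_{v,\sigma}).\tag{3}$$

Clearly $B_{v,\sigma}\ge0$. Slacks are affine in the potential. By the AM–GM inequality, the strength of a path at $m$ is therefore at most the geometric mean of its strengths at $f$ and $f'$. Thus, for paths in $F$,
$$z_{v,\sigma}(x;m)\le\sqrt{z_{v,\sigma}(x;f)\,z_{v,\sigma}(x;f')},\tag{4}$$
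and the Cauchy–Schwarz inequality gives $A_{v,\sigma}\ge0$.

We will show that each $e=(u,v)\in J$ has an endpoint $y$ and a scale $\sigma$ with $A_{y,\sigma}+B_{y,\sigma}=\Omega(1/p)$. These endpoints cover $J$, so there are more than $t$ of them, and (3) then proves the lemma.

Let $g=f-f'$ and $\zeta=g(v)-g(u)=s_e(f')-s_e(f)$. Then $\xi+s_e(f')<\zeta\le2K$. Choose a scale $\sigma$ with $10p\zeta\le\sigma<20p\zeta$, and omit it from the notation. For $y\in\{u,v\}$, let
$$X_y=\{x\in U:|g(x)-g(y)|<\zeta/2\}.$$
The sets $X_u$ and $X_v$ are disjoint. Let $\mu_y$ and $\mu'_y$ be the probability distributions proportional to $z_y(\cdot;f)$ and $z_y(\cdot;f')$, both computed in $F$.

*Case 1: $\mu'_u(X_u)\ge3/4$ and $\mu'_v(X_v)\ge3/4$.* The edge $e$ can be traversed in either direction, so we may assume $T^F_u(f')\le T^F_v(f')$. Putting $e$ in front of a path from $v$ multiplies its strength at $f'$ by at least $(1+s_e(f')/\sigma)^{-p}\ge0.9$. Use the old paths from $u$ to $X_u$, and these extended paths to $X_v$. This gives
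$$T^{F'}_u(f')\ge\tfrac34T^F_u(f')+0.9\cdot\tfrac34T^F_v(f')\ge1.4\,T^F_u(f'),$$
so $B_u\ge\ln1.4$.

*Case 2: $\mu'_y(X_y)<3/4$ for some $y\in\{u,v\}$.* Take $x\notin X_y$ with $z_y(x;m)>2^{-p}$, and a path attaining this value. Its sums $S^+$ and $S^-$ at $m$ are at most $\sigma$.

By telescoping, $S^+-S^-$ changes by $|g(x)-g(y)|\ge\zeta/2$ between $f$ and $f'$. So one of the two sums, call it $S$, changes by at least $\zeta/4\ge\sigma/(80p)$. Let $\alpha$ and $\alpha'$ be the values of $1+S/\sigma$ at $f$ and $f'$. Then $\alpha+\alpha'\le4$, and
$$\frac{\alpha\alpha'}{((\alpha+\alpha')/2)^2}=1-\Big(\frac{\alpha-\alpha'}{\alpha+\alpha'}\Big)^2\le1-\frac1{(320p)^2}.$$
Hence for this $x$, inequality (4) holds with an extra factor $\exp(-\chi)$ on the right, where $\chi=1/(2\cdot320^2p)$.

Now sum over all $x$ and divide by $\sqrt{T^F_y(f)T^F_y(f')}\ge1$. Using $\sqrt{\mu_y(x)\mu'_y(x)}\le(\mu_y(x)+\mu'_y(x))/2$, we get
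$$\exp(-A_y/2)\le1-\big(1-\exp(-\chi)\big)\frac{\mu'_y(U\setminus X_y)}2+n2^{-p}\le1-\frac{\chi}{20}.$$
The last step uses $\mu'_y(U\setminus X_y)>1/4$ and $p=40\ell$. So $A_y\ge\chi/10=\Omega(1/p)$. ∎

*Proof of Lemma 4.2.* Use Lemma 3.7, starting each bag with $F_U=Z_U=\emptyset$. Answer its oracle calls by Algorithm 3 with $t_U=\lfloor\tau|U|/N\rfloor$, running the bags of each depth in lockstep. All nodes know every returned potential and every $F_U$, so they can carry out the searches and determine the bags locally.

By Lemma 4.5, a call takes $\tilde O(|U|/(t_U+1))=\tilde O(N/\tau)$ iterations. The terms $D$ in Lemma 4.4 therefore total $\tilde O(DN/\tau)$. A bag contributes $(t_U+1)^2$ only while its call is running, for a total of $\tilde O(|U|(t_U+1))=\tilde O(|U|\tau)$. Each call adds at most $t_U$ exceptional vertices. Since $\sum_U|U|=\tilde O(N)$, both bounds follow. ∎

## 5 Conclusion

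Exact directed SSSP can be solved deterministically in $\tilde O(\sqrt n\,D^{1/4}+D)$ rounds. Randomization therefore saves at most polylogarithmic factors when $D$ is polylogarithmic or at least $n^{2/3}$. Theorem 3.1 serves all pairs at once, so it may replace sampling in other algorithms that can work with nearly shortest paths.

Three questions remain. For $D=n^\alpha$ with $0<\alpha<2/3$, the randomized bound of [CF23, RHM+23] is polynomially smaller than ours, and matching it would require a faster skeleton algorithm. Our choice of seeds uses superpolynomial local computation, which it would be good to remove. Finally, the reduction in Lemma 2.6 reweights the graph separately for each source. It thus gives no new bound for exact APSP, and we do not know whether the bound of Theorem 2.5 holds for exact distances from $k$ sources.

## References

- [ABC+24] V. Ashvinkumar, A. Bernstein, N. Cao, C. Grunau, B. Haeupler, Y. Jiang, D. Nanongkai, H.-H. Su. Parallel, distributed, and quantum exact single-source shortest paths with negative edge weights. ESA 2024.
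- [AR20] U. Agarwal, V. Ramachandran. Faster deterministic all pairs shortest paths in Congest model. SPAA 2020.
- [ARKP18] U. Agarwal, V. Ramachandran, V. King, M. Pontecorvi. A deterministic distributed algorithm for exact weighted all-pairs shortest paths in $\tilde O(n^{3/2})$ rounds. PODC 2018.
- [BBE+22] J. Blikstad, J. van den Brand, Y. Efron, S. Mukhopadhyay, D. Nanongkai. Nearly optimal communication and query complexity of bipartite matching. FOCS 2022.
- [BGW20] A. Bernstein, M. Probst Gutenberg, C. Wulff-Nilsen. Near-optimal decremental SSSP in dense weighted digraphs. FOCS 2020.
- [BN19] A. Bernstein, D. Nanongkai. Distributed exact weighted all-pairs shortest paths in near-linear time. STOC 2019.
- [BNW22] A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
- [CF23] N. Cao, J. Fineman. Parallel exact shortest paths in almost linear work and square root depth. SODA 2023.
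- [CM20] S. Chechik, D. Mukhtar. Single-source shortest paths in the CONGEST model with improved bound. PODC 2020.
- [CPS17] K. Censor-Hillel, M. Parter, G. Schwartzman. Derandomizing local distributed algorithms under bandwidth restrictions. DISC 2017.
- [DHK+12] A. Das Sarma, S. Holzer, L. Kor, A. Korman, D. Nanongkai, G. Pandurangan, D. Peleg, R. Wattenhofer. Distributed verification and hardness of distributed approximation. SIAM J. Comput., 2012.
- [Elk17] M. Elkin. Distributed exact shortest paths in sublinear time. STOC 2017.
- [FN18] S. Forster, D. Nanongkai. A faster distributed single-source shortest paths algorithm. FOCS 2018.
- [GKP98] J. Garay, S. Kutten, D. Peleg. A sublinear time distributed algorithm for minimum-weight spanning trees. SIAM J. Comput., 1998.
- [GL18] M. Ghaffari, J. Li. Improved distributed algorithms for exact shortest paths. STOC 2018.
- [HJS25] B. Haeupler, Y. Jiang, T. Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. arXiv:2511.08551.
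- [HKN16] M. Henzinger, S. Krinninger, D. Nanongkai. A deterministic almost-tight distributed algorithm for approximating single-source shortest paths. STOC 2016.
- [JST19] A. Jambulapati, A. Sidford, K. Tian. A direct $\tilde O(1/\epsilon)$ iteration parallel algorithm for optimal transport. NeurIPS 2019.
- [Kin99] V. King. Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs. FOCS 1999.
- [KL19] A. Karczmarz, J. Łącki. Reliable hubs for partially-dynamic all-pairs shortest paths in directed graphs. ESA 2019.
- [KP22] S. Kogan, M. Parter. Having hope in hops: new spanners, preservers and lower bounds for hopsets. FOCS 2022.
- [KS97] P. Klein, S. Subramanian. A randomized parallel algorithm for single-source shortest paths. J. Algorithms, 1997.
- [Li25] J. Li. Deterministic padded decompositions and negative-weight shortest paths. arXiv:2511.07859.
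- [Lov77] L. Lovász. Flats in matroids and geometric graphs. Combinatorial Surveys, 1977.
- [LP13] C. Lenzen, D. Peleg. Efficient distributed source detection with limited bandwidth. PODC 2013.
- [Nan14] D. Nanongkai. Distributed approximation algorithms for weighted shortest paths. STOC 2014.
- [RGH+22] V. Rozhoň, C. Grunau, B. Haeupler, G. Zuzic, J. Li. Undirected $(1+\varepsilon)$-shortest paths via minor-aggregates: near-optimal deterministic parallel and distributed algorithms. STOC 2022.
- [RHM+23] V. Rozhoň, B. Haeupler, A. Martinsson, C. Grunau, G. Zuzic. Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. STOC 2023.
- [She17] J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
- [UY91] J. Ullman, M. Yannakakis. High-probability parallel transitive-closure algorithms. SIAM J. Comput., 1991.
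- [Vai96] P. Vaidya. A new algorithm for minimizing convex functions over convex sets. Math. Programming, 1996.
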